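\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}

\begin{document}
\title{Linear null-cobordisms for congruence covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov conjectured that a null-cobordant manifold of bounded local geometry and volume $V$ bounds a manifold of bounded local geometry and volume $O(V)$. The known general bounds are slightly superlinear, and expanders have been suggested as a place to look for counterexamples. We prove the unoriented form of the conjecture, in every dimension, for all congruence covers of a closed manifold, whether regular or not. When the fundamental group has the congruence subgroup property, this accounts for all finite covers.

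More generally, we prove the unoriented form for all manifolds whose nets have bounded twin-width. These include the compact leaves of any smooth foliation of a closed manifold. The conjecture for arbitrary manifolds remains open.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Thom's theory \cite{Thom} decides whether a closed manifold is a boundary by computing finitely many characteristic numbers. The manifold which it bounds appears at the end of a long argument, as a transverse preimage under a nullhomotopy, and it is hard to say how large it has to be.

To make the question precise, say that a Riemannian manifold has \emph{bounded local geometry} if its sectional curvatures lie in $[-1,1]$ and its injectivity radius is at least $1$. A \emph{$C$-filling} of such a closed manifold $M$ is a compact Riemannian manifold $W$, not necessarily orientable, such that:
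\begin{itemize}
\item $\partial W$ has a collar isometric to $M\times[0,1]$;
\item the double of $W$ has sectional curvatures in $[-C,C]$ and injectivity radius at least $1/C$;
\item $\vol W\le C\vol M$.
\end{itemize}
After rescaling, $W$ has bounded local geometry and its volume is still linear in $\vol M$. Throughout this paper, cobordism is unoriented. In this setting Gromov's conjecture \cite{GrPC,GrQHT}, in the form which prescribes the metric on the boundary, reads as follows.

\begin{conj}\label{conj}
Every null-cobordant closed $n$-manifold of bounded local geometry has a $C(n)$-filling.
\end{conj}

Costantino and Thurston \cite{CT} proved a quadratic bound for triangulated $3$-manifolds. Chambers, Dotterrer, Manin and Weinberger \cite{CDMW} proved a polynomial bound in all dimensions. In an appendix to that paper, Manin and Weinberger improved this to $O(V^{1+\varepsilon})$ for every $\varepsilon>0$, where $V=\vol M$; see \cite{MW} for the PL version. Berdnikov \cite{Ber} constructed bounded degree cones of size $O(V\log^nV)$ over $n$-complexes of size $V$. Linear bounds are also known for a related bordism problem over certain groups; see \cite{Lim} and its references.

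Thom's method starts with an embedding in Euclidean space, which is wasteful for an expander. Manin and Weinberger suggest in their appendix that expanders may be important in the search for a counterexample. The standard expanding families of manifolds are the congruence covers of arithmetic ones. Given a closed connected manifold $B$ and a homomorphism $\rho:\pi_1B\to\GL_k(\Z)$, we call a connected cover of $B$ a \emph{congruence cover} if its fundamental group contains the kernel of $\rho$ modulo $N$ for some $N\ge1$. Our main result settles Conjecture \ref{conj} for these families.

\begin{thm}\label{thm:covers}
Let $B$ be a closed connected manifold of bounded local geometry, and let $\rho:\pi_1B\to\GL_k(\Z)$ be a homomorphism. There is a constant $C=C(B,\rho)$ such that every null-cobordant congruence cover of $B$ has a $C$-filling. The same holds for every null-cobordant finite regular cover of $B$.
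\end{thm}

Stiefel--Whitney numbers are multiplied by the degree of a cover. So the theorem applies to all such covers of even degree, and to those of odd degree as well if $B$ bounds.

\begin{cor}\label{cor:csp}
In the setting of Theorem \ref{thm:covers}, suppose there is a $c$ such that every finite index subgroup of $\pi_1B$ has index at most $c$ in a congruence subgroup. Then there is a $C$ such that every null-cobordant connected finite cover of $B$ has a $C$-filling.
\end{cor}

The hypothesis holds when $\pi_1B$ is an arithmetic group with finite congruence kernel. Examples are $\SL_k(\Z)$ for $k\ge3$ \cite{BMS}, and the torsion-free arithmetic subgroups of the spin group of
$$x_1^2+\dots+x_a^2-\sqrt2\,(y_1^2+\dots+y_b^2),\qquad a,b\ge4,$$
over $\mathbb Q(\sqrt2)$ \cite{Kneser}. The latter are fundamental groups of closed locally symmetric spaces. All these groups have property (T), so the finite covers of $B$ form an expander family.

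We deduce Theorem \ref{thm:covers} from a criterion which does not mention groups. A graph has \emph{twin-width} at most $w$ if it can be reduced to a point by identifying two vertices at a time, adjacent or not, without ever having a vertex of degree greater than $w$. We apply this notion to a manifold through a net at unit scale; precise definitions are in \S\ref{S:tww}.

\begin{thm}\label{thm:tww}
Every null-cobordant closed $n$-manifold of bounded local geometry and twin-width at most $w$ has a $C(n,w)$-filling.
\end{thm}

Here is a second application.

\begin{thm}\label{thm:leaves}
Let $\mathcal F$ be a smooth foliation of a closed Riemannian manifold, rescaled so that the leaves have bounded local geometry. There is a constant $C$ such that every null-cobordant compact leaf of $\mathcal F$ has a $C$-filling.
\end{thm}

\subsection{The role of twin-width}
Thom's construction does not need the ambient space to be Euclidean. Any parallelized manifold of high dimension in which $M$ is nullhomotopic will do. In the unoriented case the Thom space has finite homotopy groups in the relevant range, and an argument of Ferry and Weinberger \cite{FW} then gives a nullhomotopy with bounded Lipschitz constant, whatever the global geometry of the ambient manifold. The problem is therefore to make $M$ nullhomotopic in a complex of bounded degree and size $O(V)$.

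For a tower of double covers this is easy. The mapping telescope has bounded degree, and the sizes of its layers form a geometric series. A cover of prime level is usually not built in this way. For example, the action of $\SL_2(\Z)$ on $\mathbb P^1(\F_p)$ has no intermediate quotients.

However, we only need approximate quotients. A point of $\mathbb P^1(\F_p)$ is a sublattice of index $p$ in $\Z^2$. The space of lattices is a doubling metric space, on which each element of $\SL_2(\Z)$ acts by a Lipschitz map. If we group together lattices which are within about $r$ of each other, then a generator takes each group into boundedly many others. Letting $r$ increase gives a substitute for the tower, and twin-width is a convenient record of the result. It has the further advantage that we can run one reduction after another, any number of times, without increasing the width. This is what allows us to treat arbitrary subgroups of $\GL_k(\Z/N)$.

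\subsection{Optimality}
The linear bound cannot be improved, since the collar alone has volume $V$. On the other hand, our results fall short of Gromov's full conjecture in two ways. First, most manifolds of bounded local geometry have large twin-width. Second, our fillings need not be orientable even when $M$ is, so we prove nothing about the oriented conjecture. We discuss both points in the last section.

\subsection{Outline of the paper}
Section 2 collects definitions and two basic lemmas. In section 3 we bound the twin-width of covers defined by stabilizers of lattices, and in section 4 we extend this to all congruence covers. Section 5 turns a bound on twin-width into a cone of linear size, and section 6 turns the cone into a cobordism. The theorems above are deduced in section 7. Section 8 describes the limits of the method.

\section{Preliminaries}

\subsection{Twin-width}\label{S:tww}
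Graphs are finite and simple, and $|G|$ is the number of vertices of $G$. The \emph{flag complex} $\Fl(G)$ has a simplex for each clique of $G$. If $\mathcal P$ is a partition of the vertices, then $G/\mathcal P$ is the graph whose vertices are the parts, two of them being adjacent if some edge of $G$ joins them.

\begin{defn}
A graph $G$ \emph{contracts to $G/\mathcal Q$ with width $w$} if there is a sequence of partitions leading from the partition into singletons to $\mathcal Q$, each obtained from the one before by merging two parts, such that all the quotient graphs have degree at most $w$. The \emph{twin-width} of $G$ is the least width with which it contracts to a point.
\end{defn}

This is the strict twin-width of \cite{TW7}. On graphs of bounded degree it is equivalent to the twin-width introduced in \cite{TW1}. It does not increase on passing to a subgraph, and the width of a concatenation of contractions is the maximum of their widths.

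\begin{defn}
A \emph{net} in a closed Riemannian manifold $M$ is a finite $\frac14$-dense subset. Its \emph{graph} joins those pairs of points which are at distance at most $1$. The \emph{twin-width} of $M$ is the least twin-width of the graph of a net.
\end{defn}

It matters that the scale is fixed. Bonnet and Husz\'ar \cite{BH} showed that every compact smooth $n$-manifold has some triangulation of twin-width bounded in terms of $n$, but their triangulation may have far more than $\vol M$ simplices.

Given an action of a group and a finite symmetric subset $S$ of the group, the \emph{Schreier graph} joins $x$ to $sx$ for $s\in S$.

\begin{lem}\label{lem:schreier}
Let $B$ be a closed connected Riemannian manifold with fundamental group $\Gamma$. There are a finite symmetric set $S\subset\Gamma$ and a number $w_0$ with the following property. If $\Lambda\le\Gamma$ has finite index and the Schreier graph of $\Gamma/\Lambda$ has twin-width $w$, then the corresponding cover has twin-width at most $\max(w,w_0)$.
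\end{lem}
\begin{proof}
Choose a net $\mathcal N\subset B$ and join each of its points to the basepoint by a path. The preimage of $\mathcal N$ is a net in the cover, which the paths identify with $\mathcal N\times\Gamma/\Lambda$. There are finitely many homotopy classes of paths of length at most $1$ between points of $\mathcal N$. Hence there is a finite symmetric set $S\ni1$, independent of $\Lambda$, such that all neighbors of $(u,x)$ lie in $\mathcal N\times Sx$. Merging each set $\mathcal N\times\{x\}$ to a point has width at most $|\mathcal N||S|$ and leaves a subgraph of the Schreier graph.
\end{proof}

\subsection{Doubling metrics}
A metric space is \emph{$D$-doubling} if each subset of diameter at most $r$ is a union of $D$ sets of diameter at most $r/2$. Subspaces are again $D$-doubling. The quotient by a finite group of isometries is $D^2$-doubling, since a set of diameter $r$ lies in the image of a ball of radius $r$.

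Bounded twin-width is known for iterated double covers \cite{TW2} and for groups of polynomial growth \cite{TW7}. The next lemma is in the same spirit, but the metric in it need not be related to the distance in the graph. The partitions in the proof are the usual dyadic ones, as in \cite{Christ}.

\begin{lem}\label{lem:doubling}
Let $\mathcal Q$ partition the vertices of a graph $G$ into sets, called fibers, each of which has a $D$-doubling metric. Suppose we are given $s$ partially defined maps of the vertex set to itself, such that:
\begin{enumerate}
\item each neighbor of a vertex $x$ is the image of $x$ under one of the maps;
\item each map, restricted to a fiber, takes values in a single fiber and is $\lambda$-Lipschitz.
\end{enumerate}
Then $G$ contracts to $G/\mathcal Q$ with width bounded in terms of $D$, $s$ and $\lambda$.
\end{lem}
\begin{proof}
Choose $j_0\in\Z$ so that each fiber is $2^{j_0}$-separated, and let $X_{j_0}$ be the whole vertex set. For $j>j_0$, let $X_j$ be a maximal subset of $X_{j-1}$ which is $2^j$-separated in each fiber. Give each point of $X_{j-1}$ a parent in $X_j$, in the same fiber and at distance less than $2^j$. Let $\mathcal P_j$ partition the vertices according to their ancestor in $X_j$. Each part lies within $2^{j+1}$ of this ancestor, and $\mathcal P_j=\mathcal Q$ for large $j$.

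The image of a part of $\mathcal P_j$ under one of the maps has diameter at most $\lambda2^{j+2}$. The ancestors of the parts which it meets are $2^j$-separated and form a set of diameter at most $(\lambda+1)2^{j+2}$. So their number is at most some $a=a(D,\lambda)$, and $G/\mathcal P_j$ has degree at most $sa$. Similarly, a point of $X_j$ has at most $D^3$ children. We may therefore pass from $\mathcal P_{j-1}$ to $\mathcal P_j$ by merging parts in any order, and the degree never exceeds $D^3sa$.
\end{proof}

\subsection{Nullhomotopies of bounded Lipschitz constant}
The following is due to Ferry and Weinberger \cite{FW}; for relative versions see \cite{CDMW}. We recall the proof, since we need the constant to be independent of the domain.

\begin{lem}\label{lem:FW}
Let $T$ be a finite connected simplicial complex with a base vertex $*$, such that $\pi_i(T)$ is finite for $i\le d+1$. Let $(X,A)$ be a finite $d$-dimensional simplicial pair, with the standard metric on each simplex. Suppose that $f:(X,A)\to(T,*)$ is $L$-Lipschitz on each simplex and is nullhomotopic rel $A$. Then it has a nullhomotopy rel $A$ which is $C(T,d,L)$-Lipschitz on each cell $\sigma\times[0,1]$.
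\end{lem}
\begin{proof}
After a bounded number of barycentric subdivisions and a linear homotopy rel $A$, we may assume that $f$ is simplicial. Take any nullhomotopy rel $A$. We modify it on the cells $\sigma\times[0,1]$ with $\sigma\not\subset A$, by induction on $\dim\sigma$, so that its restriction to each cell belongs to a finite list of Lipschitz maps depending only on $T$ and $d$. By induction there are finitely many possible maps on the boundary of the cell. Each has finitely many extensions up to homotopy rel boundary, and we fix a Lipschitz representative of each class in advance. Deform the nullhomotopy on the cell to the representative of its class, and carry the deformation to higher cells by homotopy extension.
\end{proof}

\section{The case of Hecke covers}

We begin with covers whose fundamental group is the stabilizer of a finite index sublattice of $\Z^k$. We call these \emph{Hecke covers}; the model is $\Gamma_0(N)$, which is the stabilizer of $\Z\oplus N\Z$.

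\begin{lem}\label{lem:lattices}
The set $\mathcal L_r$ of lattices in $\R^r$ has a doubling metric for which every element of $\GL_r(\R)$ acts by a Lipschitz map.
\end{lem}
\begin{proof}
Give a path $t\mapsto g(t)L$ the length $\int\|\dot gg^{-1}\|\,dt$, using the Hilbert--Schmidt norm. The resulting metric on $\mathcal L_r=\GL_r^+(\R)/\SL_r(\Z)$ is the quotient of a right-invariant Riemannian metric. A matrix $a$ multiplies lengths by at most $\|a\|\|a^{-1}\|$.

Let $\lambda_1,\dots,\lambda_r$ be the successive minima of $L$, and set $\mu(L)=(\log\lambda_i)_i\in\R^r$. By Minkowski's reduction theory, $L$ has a positively oriented basis $b_1,\dots,b_r$ such that $|b_i|$ is comparable to $\lambda_i$ and $\det(b_i)$ is comparable to $\prod\lambda_i$, with constants depending only on $r$. The matrix with columns $b_i/\lambda_i$ thus lies in a fixed compact subset of $\GL_r^+(\R)$. So $L$ is a bounded distance from $\bigoplus\lambda_i\Z e_i$, and
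$$\|\mu(L)-\mu(L')\|_\infty\le d(L,L')\le\|\mu(L)-\mu(L')\|_2+c_r.$$

Consider a set of diameter at most $R$. If $R\ge4c_r$, cut its image under $\mu$ into boundedly many pieces of Euclidean diameter $R/4$. Their preimages have diameter at most $R/2$. If $R\le4c_r$, the set lies in the image of a ball of radius $R$ in $\GL_r^+(\R)$. Since this group is a homogeneous Riemannian manifold, the ball is covered by boundedly many balls of radius $R/4$.
\end{proof}

\begin{prop}
For fixed $B$ and $\rho$, the Hecke covers of $B$ have bounded twin-width.
\end{prop}
\begin{proof}
In the notation of Lemma \ref{lem:schreier}, $\Gamma/\Lambda$ is an orbit in $\mathcal L_k$. Apply Lemma \ref{lem:doubling} to its Schreier graph, with a single fiber and with the maps given by the elements of $S$.
\end{proof}

\section{Climbing through congruence subgroups}

Fix $k$ and a finite symmetric set $S\subset\GL_k(\Z)$. In this section, ``bounded'' means bounded in terms of $k$ and $S$. Write $K=\GL_k(\Z/N)$, and for $H\le K$ let $\Sigma(H)$ be the Schreier graph of $K/H$.

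\begin{thm}\label{thm:congruence}
The twin-width of $\Sigma(H)$ is bounded independently of $N$ and $H$.
\end{thm}

Call an inclusion $H\le H'$ \emph{tame} if $\Sigma(H)$ contracts to $\Sigma(H')$ with bounded width. A chain of inclusions which are tame with a common bound is tame with the same bound, however long it is. We will join $H$ to $K$ by such a chain.

\subsection{Three kinds of tame inclusion}
For a prime $p$ dividing $N$, the group $K$ acts on the matrices $M_k(\F_p)$ by conjugation. It also acts by left translation on the space $R_d(\F_p)$ of polynomials of degree at most $d$ in the entries of a $k\times k$ matrix.

\begin{lem}\label{lem:tame}
An inclusion $H\le H'$ of bounded index is tame. So is an inclusion of any of the following three kinds.
\begin{enumerate}[label=(\alph*)]
\item $H'=HE$, where $E_0\le E$ are normal subgroups of $H'$ and $E_0\le H$. There is a bounded number of characters $E/E_0\to S^1$ which have trivial common kernel and are permuted by $H$.
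\item $H'=HE$, where $E$ is normal in $H'$. There are $H'$-invariant subspaces $U_0\subset U\subset M_k(\F_p)$ and an $H'$-equivariant epimorphism $\theta:E\to U/U_0$ whose kernel lies in $H$.
\item $H$ is the stabilizer in $H'$ of a subspace $I\subset R_d(\F_p)$, where $d$ is bounded.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{lem:doubling}, it suffices to put uniformly doubling metrics on the fibers of $K/H\to K/H'$ so that $S$ acts by uniformly Lipschitz maps. Any $H'$-invariant metric on $H'/H$ can be carried to all the fibers, and $K$ then acts by isometries. For bounded index we use the discrete metric.

(a) The metric $\max_\chi|\chi(x)-\chi(y)|$ makes $E/E_0$ a subset of a torus of bounded dimension. It is invariant under translations and under $H$. It therefore descends to an $H'$-invariant doubling metric on $H'/H=E/(E\cap H)$.

(b) By equivariance, $E$ acts trivially on $U/U_0$. So the subspace $\theta(E\cap H)$ is $H'$-invariant, and after enlarging $U_0$ we may assume that $\ker\theta=E\cap H$. For $u\in M_k(\F_p)$, let $|u|$ be its distance from $0$ in the flat torus $M_k(\R)/pM_k(\Z)$. For $g\in K$ and $e,e'\in E$, set
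$$d(geH,ge'H)=\min\{\,|gug^{-1}| : u\in\theta(e)-\theta(e')\,\}.$$
Equivariance shows that this does not depend on the choice of $g$ within $gH'$. The fiber over $gH'$ is then isometric to $gUg^{-1}/gU_0g^{-1}$. This is a quotient of a subgroup of a cubical torus of dimension $k^2$, so it is uniformly doubling. Since $s\in S$ acts on the torus by conjugation by an integer matrix, it multiplies distances by at most $\|s\|\|s^{-1}\|$.

(c) Send $gH$ to the lattice $\{f\in R_d(\Z): f\bmod p\in gI\}$ in $R_d(\R)$. This map is $\GL_k(\Z)$-equivariant and is injective on each fiber. Pull back the metric of Lemma \ref{lem:lattices}.
\end{proof}

\subsection{Subgroups of $\GL_k(\F_p)$}
We use two structure theorems.

\begin{thm*}[Larsen--Pink {\cite[Theorem 0.2]{LP}}]
There is a number $J=J(k)$ such that every $G\le\GL_k(\F_p)$ has normal subgroups $G_3\le G_2\le G_1$ with the following properties. The index $[G:G_1]$ is at most $J$; the group $G_1/G_2$ is a product, possibly empty, of finite simple groups of Lie type in characteristic $p$; the group $G_2/G_3$ is abelian of order prime to $p$; and $G_3$ is a $p$-group.
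\end{thm*}

For $G\le\GL_k(\F_p)$ with $p>k$, let $G^+$ be the subgroup generated by the elements of order $p$. Let $\mathbf A\le\GL_k(\overline\F_p)$ be the algebraic group generated by the one-parameter subgroups $t\mapsto\exp(t\log x)$, where $x$ runs over these elements.

\begin{thm*}[Nori {\cite[Theorems B and C, Remark 3.6]{Nori}}]
There is a number $c=c(k)$ such that the following holds when $p$ is sufficiently large in terms of $k$. The group $G^+$ has index at most $c$ in $\mathbf A\cap\GL_k(\F_p)$, and there is an abelian subgroup $F\le G$ such that $FG^+$ is normal of index at most $c$ in $G$.
\end{thm*}

Since $p>k$, the $p$-part of $F$ lies in $G^+$, so we may take $F$ of order prime to $p$. Fix $p_0\ge\max(J,k,7)$ such that Nori's theorem holds for $p>p_0$.

\begin{lem}\label{lem:envelope}
Let $p>p_0$ and $G\le\GL_k(\F_p)$. There are subgroups $G\le G'\le G''\le\GL_k(\F_p)$ such that the first inclusion has bounded index, the second is of kind (a), and the third is of kind (c).
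\end{lem}
\begin{proof}
Let $\mathbf Z$ be the group of invertible matrices in the $\overline\F_p$-span of $F$ which normalize $\mathbf A$. It contains $F$. Since $F$ is simultaneously diagonalizable, $\mathbf Z$ is a closed subgroup of a torus of rank $k$. Set
$$\mathbf B=\bigcap_{g\in G}g\,\mathbf Z\mathbf A\,g^{-1},\qquad E=\mathbf B\cap\GL_k(\F_p),\qquad E_0=\mathbf A\cap\GL_k(\F_p).$$
The group $\mathbf B$ is normalized by $G$ and contains both $\mathbf A$ and $FG^+$. We take $G'=GE_0$ and $G''=GE$. By Nori's theorem, $[G':G]\le c$.

The group $E/E_0$ embeds in $\mathbf Z/(\mathbf Z\cap\mathbf A)$. This is a diagonalizable group whose character group is a subquotient of $\Z^k$. Hence $E/E_0$ has $k$ characters with trivial common kernel, which we regard as taking values in $S^1$ through a fixed embedding $\overline\F_p^\times\to S^1$. The group $FG^+$ acts trivially on $E/E_0$, because $\mathbf Z\mathbf A/\mathbf A$ is abelian. So these characters have at most $kc$ translates under $G'$, and $G'\le G''$ is of kind (a).

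Next we claim that $G\mathbf B$ is cut out of $\GL_k(\overline\F_p)$ by polynomials of bounded degree. This property is preserved by translations, intersections, and bounded unions and products. It also passes to the closure of the image under a polynomial map of bounded degree \cite[\S3]{BGT}. The group $\mathbf A$ has the property, since it is a product of at most $2k^2$ of its generating one-parameter subgroups \cite[Proposition 2.2]{Borel}, each of which is a polynomial curve of degree less than $k$. The group $\mathbf Z$ has it, since it is defined by linear equations together with the equations $f(zaz^{-1})=0$, where $a\in\mathbf A$ and $f$ runs over the defining equations of $\mathbf A$. Therefore $\mathbf Z\mathbf A$ and $\mathbf B$ have it. The claim follows, as $G\mathbf B$ is a union of at most $c$ cosets of $\mathbf B$.

Let $d$ be the resulting bound, and let $I\subset R_d(\F_p)$ consist of the polynomials which vanish on $G''=G\mathbf B\cap\GL_k(\F_p)$. Vanishing at an $\F_p$-point is a linear condition defined over $\F_p$, so the defining equations of $G\mathbf B$ lie in $I\otimes\overline\F_p$. Thus the zero set of $I$ in $\GL_k(\F_p)$ is exactly $G''$. A left translation preserving $I$ preserves this zero set, and so the stabilizer of $I$ is $G''$.
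\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:congruence}]
We first reduce to squarefree level. If $p^2$ divides $N$, let $E\le K$ be the kernel of reduction modulo $N/p$. The map $1+(N/p)u\mapsto u\bmod p$ is an equivariant isomorphism $E\to M_k(\F_p)$. So $H\le HE$ is of kind (b), and $\Sigma(HE)$ is a Schreier graph of level $N/p$. Repeating this, we may assume that $K=\prod_{p\mid N}\GL_k(\F_p)$.

Let $H_p$ be the projection of $H$ to the factor at $p$, and let $P=\prod H_p$. We show next that $H\le P$ is tame. Apply the Larsen--Pink theorem to $G=H_p$. The span $R$ of $\{u-1:u\in G_3\}$ is a nilpotent subalgebra of $M_k(\F_p)$ which is normalized by $G$. We use it to refine the Larsen--Pink series by the subgroups $G_3\cap(1+R^i)$. Going through the primes one at a time, we obtain a series $1=P_0\le\dots\le P_t=P$ of normal subgroups of $P$. Each factor $P_j/P_{j-1}$ comes from a single prime $p$, and there are four cases for the inclusion $HP_{j-1}\le HP_j$.
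\begin{enumerate}
\item The factor is $G/G_1$, or $p\le p_0$. Then the inclusion has bounded index.
\item The factor is $(G_3\cap(1+R^i))/(G_3\cap(1+R^{i+1}))$. The map $u\mapsto u-1$ embeds it equivariantly as a subspace of $R^i/R^{i+1}$, so the inclusion is of kind (b).
\item The factor is $G_2/G_3$. The composition factors of the $G_2$-module $\overline\F_p^{\,k}$ are $k$ characters of $G_2/G_3$, and they are permuted by $G$. An element of their common kernel is unipotent, so it lies in $G_3$. The inclusion is of kind (a).
\item The factor is $G_1/G_2$ and $p>p_0$. We claim that $HP_{j-1}=HP_j$.
\end{enumerate}
The claim is an instance of the familiar independence of different primes; compare \cite{Serre}. Let $e(H)$ be the product of the orders of those composition factors of $H$ which are of Lie type in characteristic $p$. Since $H$ surjects onto $H_p$, we have $e(H)\ge|P_j/P_{j-1}|$. On the other hand, $H$ has a series with factors
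$$(H\cap P_i)/(H\cap P_{i-1})\le P_i/P_{i-1},$$
and only $i=j$ can contribute to $e(H)$. Indeed, the other factors at $p$ are abelian or have order at most $J<p$. At a prime $q\ne p$, a nonabelian composition factor of any subgroup of $\GL_k(\F_q)$ has order at most $J$ or is of Lie type in characteristic $q$. Isomorphisms between simple groups of Lie type in different characteristics involve only primes up to $7$ \cite[Theorem 2.2.10]{GLS}, so such a factor does not contribute either. It follows that $H\cap P_j$ surjects onto $P_j/P_{j-1}$, which proves the claim.

Finally, we enlarge the factors of $P$ to $\GL_k(\F_p)$, one prime at a time. For $p\le p_0$ the index is bounded, and for $p>p_0$ we use Lemma \ref{lem:envelope}. Thus $P\le K$ is tame, and $\Sigma(K)$ is a point.
\end{proof}

\section{Cones of linear size}

A contraction of a graph gives a sequence of simplicial maps which ends at a point. Its mapping telescope has quadratic size, because all the vertices are copied at every step. If we copy only the two vertices being merged, the size is linear, but a vertex which survives for a long time may acquire large degree. The remedy is to copy a vertex as soon as its degree has grown too much. This is the node-splitting device of Driscoll, Sarnak, Sleator and Tarjan \cite{DSST}.

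\begin{prop}\label{prop:cone}
Let $G$ have twin-width at most $w\ge1$. Then $G$ is a subgraph of a graph $\hat G$ of degree at most $5w+2$, with $|\hat G|\le3|G|$, such that the inclusion $\Fl(G)\to\Fl(\hat G)$ is nullhomotopic.
\end{prop}
\begin{proof}
We follow a contraction of width $w$ and add vertices to $G$ as we go. At each moment every part of the current partition has one \emph{active} vertex, and the active vertices of adjacent parts are adjacent. At the start the active vertices are those of $G$. We use two operations.
\begin{itemize}
\item To \emph{merge} parts $Q$ and $Q'$, add a vertex $z$ and join it to the active vertices of $Q$, of $Q'$, and of all parts adjacent to $Q\cup Q'$. Then $z$ becomes the active vertex of $Q\cup Q'$.
\item To \emph{renew} a part $Q$, add a vertex $z$ and join it to the active vertices of $Q$ and of all parts adjacent to $Q$. Then $z$ becomes the active vertex of $Q$.
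\end{itemize}
Sending each vertex of $G$ to the active vertex of its part defines a simplicial map $\Fl(G)\to\Fl(\hat G)$. Let $f$ and $f'$ be these maps before and after an operation, and let $\sigma$ be a clique of $G$. Either $f=f'$ on $\sigma$, or every vertex of $f(\sigma)$ is joined to $z$. In both cases $f(\sigma)\cup f'(\sigma)$ is a clique, so $f$ and $f'$ are homotopic. The first of these maps is the inclusion and the last is constant.

It remains to schedule the renewals. The \emph{load} of an active vertex is the number of edges which later operations have attached to it. After each merge we work in rounds, until all loads are less than $2w$. In a round we list the parts whose active vertex has load at least $2w$, and renew each listed part once.

A vertex gains at most $w$ in load during a round. Hence all loads are less than $3w$ at the start of every round, and less than $4w$ at all times. A vertex is created with at most $w+2$ edges. It gains one further edge when it ceases to be active, and none afterwards. So its degree is at most $5w+2$.

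Each operation adds at most $w$ to the loads of the remaining active vertices, and each renewal retires a load of at least $2w$. The total load is never negative, so the number of renewals never exceeds the number of merges. In particular the rounds terminate. There are $|G|-1$ merges, and therefore $|\hat G|\le3|G|$.
\end{proof}

\section{From cones to cobordisms}

\begin{prop}\label{prop:thom}
Let $(M,g)$ be a null-cobordant closed $n$-manifold of bounded local geometry, and let $G$ be the graph of a net in $M$. Suppose that $G$ is a subgraph of a graph $\hat G$ of degree at most $\Delta$, that $|\hat G|\le\Delta|G|$, and that $\Fl(G)\to\Fl(\hat G)$ is nullhomotopic. Then $M$ has a $C(n,\Delta)$-filling.
\end{prop}

As in \cite{CDMW}, we keep track of constants in the Pontryagin--Thom construction. The ambient space, however, is a flat thickening of $\Fl(\hat G)$. In this section all constants depend only on $n$ and $\Delta$, and ``bounded derivatives'' means that there is such a bound for each order. Note that $|G|\le C\vol M$, since the balls of radius $\frac12$ around the net points have volume bounded below and cover each point at most $\Delta+1$ times.

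\subsection{A flat ambient manifold}
Let $m=\max(\Delta^2+1,2n+3)$. Choose a coloring $\kappa$ of the vertices of $\hat G$ by $\{1,\dots,m\}$ in which distinct vertices at distance at most $2$ have different colors. Define
$$Y=\bigl\{(\sigma,x):\sigma\text{ is a clique of }\hat G,\ x\in\R^m,\ \max_ix_i>0,\ \kappa(\sigma)=\{i:x_i\ge0\}\bigr\}.$$
This set is covered by the subsets $Y_v=\{(\sigma,x):v\in\sigma,\ x_{\kappa(v)}>0\}$. The projection $Y_v\to\R^m$ is injective, because $\kappa$ is injective on $v$ and its neighbors. A small perturbation of $x$ can only shrink the set $\{i:x_i\ge0\}$, so the images of $Y_v$ and of $Y_v\cap Y_{v'}$ are open. These projections thus form an atlas whose transition maps are identities.

Two distinct points with the same $x$ lie in charts $Y_v$ and $Y_{v'}$ where $v\ne v'$ have the same color, and such charts are disjoint. So $Y$ is a Hausdorff flat manifold with a local isometry to $\R^m$.

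Define $j:\Fl(\hat G)\to Y$ by sending $\sum t_vv$ to $(\sigma,x)$, where
$$x_i=-1+2m\sum_{\kappa(v)=i}t_v,\qquad\sigma=\{v:2mt_v\ge1\}.$$
Some $v$ has $t_v\ge1/m$. Then $x_{\kappa(v)}\ge1$, while $x_i=-1$ for every color which does not occur in the support of $(t_v)$. It follows that
\begin{equation}\label{eq:cube}
\text{the chart $Y_v$ contains the cube $x+(-1,1)^m$.}
\end{equation}

\subsection{The embedding}
By \cite[Theorem 1.12]{CFG}, there is a metric $g'$ which is $2$-bilipschitz to $g$, whose connection differs from that of $g$ by a bounded tensor, and whose curvature has bounded derivatives. Its injectivity radius is bounded below by \cite{CGT}. We measure derivatives on $M$ using $g'$.

Fix a small constant $r$ and a maximal $r$-separated set $\{a\}$ in $(M,g')$. Take bump functions $0\le\chi_a\le1$ with bounded derivatives, equal to $1$ on $B(a,r)$ and supported in $B(a,2r)$. Normalize them to have sum $1$ and group them according to a nearest point of the net. This gives a partition of unity $(\varphi_v)_{v\in G}$ with bounded derivatives, such that $\varphi_v$ is supported within $g$-distance $\frac12$ of $v$. It defines a map $\varphi:M\to\Fl(G)$.

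Next, color the points $a$ with boundedly many colors, so that points of the same color are more than $2$ apart for $g$. For each color, sum the maps $\chi_a\cdot(1,\exp_a^{-1}):M\to\R^{n+1}$ over the points of that color. Together these sums form a map $\psi:M\to[-1,1]^{m'}$ with bounded derivatives, where $m'$ is bounded. It satisfies
$$|\psi(p)-\psi(q)|\ge c\,d(p,q)\qquad\text{whenever }d(p,q)\le1,$$
where $d$ is the distance of $g$. Indeed, choose $a$ with $\chi_a(p)=1$. Either $\chi_a(q)\le\frac12$, or the normal coordinates of both $p$ and $q$ at $a$ can be read off from $\psi$ by dividing by a number in $[\frac12,1]$.

Let $\Omega=Y\times\R^{m'}$ and $\iota=(j\circ\varphi,\psi):M\to\Omega$. If $\iota(p)$ and $\iota(q)$ are less than $1$ apart, then by \eqref{eq:cube} some $\varphi_v$ is positive at both $p$ and $q$, so $d(p,q)\le1$. Hence
$$d_\Omega(\iota(p),\iota(q))\ge c\min(d(p,q),1)$$
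for all $p$ and $q$. Since $\iota$ has bounded derivatives, it is an embedding, and it has a tubular neighborhood of constant radius $2\delta\le\frac14$.

The image of $\iota$ lies in the compact set $Z=j(\Fl(\hat G))\times[-1,1]^{m'}$, and $\iota$ is nullhomotopic in $Z$. Lift the cubical grid of side $\frac14$ from Euclidean space to $\Omega$. Let $X$ be the union of the closed cubes which meet the closed $\frac14$-neighborhood of $Z$; these cubes lie entirely in $\Omega$ by \eqref{eq:cube}. Each chart contributes boundedly many of them, so $X$ consists of at most $C|\hat G|\le C'\vol M$ cubes. Let $A$ be the frontier of $X$, and triangulate $(X,A)$ barycentrically.

\subsection{The nullhomotopy}
Let $d=\dim\Omega$, $\nu=d-n$ and $\ell=2d$. Regard the Grassmannian of $\nu$-planes in $\R^\ell$ as a set of orthogonal projections $P$, and let $\gamma=\{(P,s):s\in\R^\ell,\ Ps=s\}$ be its tautological bundle. Form the Thom space $T$ by smoothly triangulating the unit disk bundle and attaching a cone, with vertex $*$, to its boundary. Since $\nu\ge n+3$, Thom's theorem \cite{Thom} identifies $\pi_i(T)$, for $i\le d+1$, with the unoriented cobordism group in dimension $i-\nu$. In particular these homotopy groups are finite. This is the one step which uses that cobordism is unoriented.

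Fix a Lipschitz collapse map $\pi:\gamma\to T$ which is the identity on the disk bundle, takes $\{1\le|s|\le2\}$ radially onto the cone, and takes $\{|s|\ge2\}$ to $*$. The tangent spaces of $\Omega$ are identified with $\R^d\subset\R^\ell$. Let $P_p$ be the projection onto the normal space at $\iota(p)$. Define $f:\Omega\to T$ by
$$f(\iota(p)+\xi)=\pi(P_p,\xi/\delta)$$
for normal vectors $\xi$ with $|\xi|\le2\delta$, and by $f=*$ elsewhere. This map has bounded Lipschitz constant.

Write $M=\partial W_0$, with no control on $W_0$. Since $\iota$ is nullhomotopic in $Z$, it extends over $W_0$. By general position, we can turn the extension into an embedding of $W_0$ in $\operatorname{int}X\times[0,1)$ which is a product near the boundary. The Pontryagin--Thom map of this embedding shows that $f|_X$ is nullhomotopic rel $A$. Lemma \ref{lem:FW} now gives a map
$$F:\Omega\times\R\to T$$
with bounded Lipschitz constant, equal to $f$ for $t\le0$, and equal to $*$ for $t\ge1$ and outside $X\times\R$.

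\subsection{Uniform transversality}
Where $F$ takes values in the open disk bundle, write $F=(P,s)$. For $b<1$ let $U_b=\{|s|\le b\}$; these sets stay fixed in what follows. There is a constant $0<\varepsilon<1$ such that, for $b\le\frac34$, the $\varepsilon$-ball around any point of $U_b$ is Euclidean and lies in $U_{b+1/8}$.

On $U_{3/4}$, convolve $(P,s)$ with a bump function of small constant radius. Interpolate with the original map over $-2\le t\le-1$, where that map is already smooth with bounded derivatives. Then project back to $\gamma$. We obtain a smooth map, still written $(P,s)$, which has bounded derivatives, is within $\frac18$ of the original, and is unchanged for $t\le-2$.

Say that $s$ is \emph{$\eta$-transverse} at a point if either $|s|\ge\eta$ there, or the image of the unit ball under $P\circ ds$ contains the $\eta$-ball of $\operatorname{im}P$. Adding a section of $\operatorname{im}P$ of $C^1$-norm at most $\eta/2$ leaves it $\eta/2$-transverse. For $t\le-2$, our section is already $1$-transverse.

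We need the following local statement. For each $\tau>0$ there is an $\eta>0$, depending only on $\tau$, on our constants, and on the bounds for the derivatives of $(P,s)$, such that on any closed $\varepsilon/2$-ball centered in $U_{1/2}$, the section $s+Py$ is $\eta$-transverse for some $y\in\R^\ell$ with $|y|<\tau$. For a single pair $(P,s)$, Sard's theorem provides such a $y$ and some $\eta$. The same $y$ works, with $\eta/2$, for all $C^1$-nearby pairs. The pairs satisfying the given bounds form a compact set in the $C^\infty$ topology, so a single $\eta$ works for all of them.

We pass from local to global in the manner of Donaldson \cite{Don}. Cover $U_{1/2}\cap\{t\ge-2\}$ by the $\varepsilon/2$-balls around a maximal $\varepsilon/2$-separated subset. Sort them into boundedly many classes, so that within each class the concentric $\varepsilon$-balls are disjoint. Treat the classes in turn. For each ball of the current class, add $\beta Py$ to $s$, where $\beta$ is a standard bump function equal to $1$ on the ball and supported in the concentric $\varepsilon$-ball, and $y$ comes from the local statement. At each stage take $\tau$ so small that half of the transversality achieved so far is kept, and that the total change in $s$ is less than $\frac18$. The derivatives stay bounded throughout.

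At the end, $s$ is $\eta$-transverse on all of $U_{3/4}$ for a constant $\eta$. It is unchanged for $t\le-3$, and its zeros lie in $U_{1/4}$. Therefore
$$W=\{s=0\}\cap\{t\ge-4\}$$
is a compact $(n+1)$-manifold whose boundary has the collar $\iota(M)\times[-4,-3]$. By the implicit function theorem, in a ball of constant radius around each of its points the zero set is the graph of a function with bounded derivatives. So the double of $W$ has bounded curvature, and its injectivity radius is bounded below. Moreover $W\subset X\times[-4,1]$, and the part of $W$ over each cube of $X$ has bounded volume. Thus $\vol W\le C\vol M$.

\subsection{The metric on the boundary}
The metric $g_1$ induced by $\iota$ is uniformly bilipschitz to $g$. Both metrics have bounded curvature, and their connections differ by a bounded tensor. Attach to $W$ the cylinder $M\times[0,3]$ with the metric
$$dt^2+(1-\chi(t))\,g+\chi(t)\,g_1,$$
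where $\chi$ is a fixed cutoff function equal to $0$ on $[0,1]$ and to $1$ on $[2,3]$.

To bound its curvature, use normal coordinates for $g_1$ at a point. There both metrics have bounded $1$-jets. Up to bounded terms, the curvature tensor of the cylinder is then a constant coefficient linear expression in the second derivatives of its metric along $M$. This expression is a convex combination of the corresponding ones for $g$ and $g_1$, so it is bounded. Unit balls in the cylinder have volume bounded below, and hence so is the injectivity radius \cite{CGT}. The added volume is at most $C\vol M$. This proves Proposition \ref{prop:thom}.\qed

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:tww}]
We may assume $w\ge1$. Choose a net whose graph has twin-width at most $w$. Apply Proposition \ref{prop:cone}, and then Proposition \ref{prop:thom} with $\Delta=5w+2$.
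\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:covers}]
Let $\Gamma=\pi_1B$, and let $S$ be as in Lemma \ref{lem:schreier}. Every finite cover of $B$ has bounded local geometry. Suppose that $\Lambda\le\Gamma$ contains the kernel of $\Gamma\to\GL_k(\Z/N)$, and let $H$ be the image of $\Lambda$. Then $\Gamma/\Lambda$ embeds equivariantly in $\GL_k(\Z/N)/H$. So its Schreier graph is a subgraph of $\Sigma(H)$, formed with respect to $\rho(S)$. Theorem \ref{thm:congruence} and Lemma \ref{lem:schreier} bound the twin-width of the cover, and Theorem \ref{thm:tww} gives the filling.

Now let $M\to B$ be a regular cover. If its degree is even, there is a deck transformation $\tau$ of order $2$, which moves every point a distance at least $2$. The quotient of $M\times[-2,2]$ by $(p,t)\mapsto(\tau p,-t)$ is the required filling. If the degree is odd, the deck group is solvable by the Feit--Thompson theorem \cite{FT}. So there is a chain $\Lambda=\Lambda_0\lhd\Lambda_1\lhd\dots\lhd\Lambda_t=\Gamma$ with cyclic quotients. Embedding $\Lambda_{i+1}/\Lambda_i$ in the circle gives uniformly doubling metrics on the fibers of $\Gamma/\Lambda_i\to\Gamma/\Lambda_{i+1}$, and $\Gamma$ acts on them by isometries. Lemma \ref{lem:doubling} again bounds the twin-width.
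\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:csp}]
Suppose $\Lambda$ has index at most $c$ in a congruence subgroup $\Lambda'$. The Schreier graph of $\Gamma/\Lambda$ contracts to that of $\Gamma/\Lambda'$ with width at most $c|S|$. Now argue as above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:leaves}]
Choose a finite foliated atlas in which a plaque of one chart meets at most one plaque of any other, and whose charts and transition maps extend smoothly past the closures of their domains. Choose finitely many transversals of these charts whose union is $\frac14$-dense in every leaf. They meet a compact leaf in a net. We give this net the metric of the ambient closed manifold, which is doubling.

A leafwise path of length at most $1$ is covered by a chain of boundedly many plaques. Each sequence of charts of this length, together with a first and a last transversal, defines a partial holonomy map. There are finitely many such maps, and each is Lipschitz. Every neighbor of a net point is its image under one of them. Lemma \ref{lem:doubling}, with a single fiber, bounds the twin-width independently of the leaf, and Theorem \ref{thm:tww} applies.
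\end{proof}

\section{Some limits of the method}

\subsection{Covers of large twin-width}
The number of graphs of twin-width at most $w$ on $d$ labeled vertices is at most $d!\,c_w^d$ \cite{TW2}. A Schreier graph for a fixed generating set determines the action up to exponentially many choices. On the other hand, a group which surjects onto a nonabelian free group has at least $(d!)^2$ actions on $d$ points. So for a closed hyperbolic surface, for instance, the proportion of actions whose Schreier graph has twin-width at most $w$ tends to zero. Our argument does not apply to such random covers. We do not know whether they have fillings of linear volume, even in dimension two.

\subsection{Orientations}
Let $M_r\to\dots\to M_0$ be a tower of double covers of a closed oriented triangulated $n$-manifold, and suppose $M_r$ has $V$ top simplices. The mapping telescope, with a cone attached to $M_0$, is a contractible $(n+1)$-complex of size $O(V)$ whose degree is bounded independently of $r$. It contains exactly one integral chain with boundary $[M_r]$. This chain has multiplicity $2^{r-i}$ on the cylinder of $M_i\to M_{i-1}$, so its mass is of order $rV$. Any oriented filling which maps simplicially to the telescope, extending the inclusion of $M_r$, must have at least this many simplices.

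Modulo $2$ the multiplicities do not matter, and Lemma \ref{lem:FW} is the homotopical form of that fact. An oriented version of Theorem \ref{thm:covers} along these lines would need cones in which the fundamental class also bounds a chain of linear mass.

\end{document}
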